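\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\M}{\mathcal{M}}
\newcommand{\FO}{{\rm FO}}
\newcommand{\ESO}{{\rm ESO}}
\newcommand{\NP}{{\rm NP}}
\newcommand{\NTIME}{{\rm NTIME}}
\newcommand{\NRAM}[1]{\NTIME_{\rm RAM}(#1)}
\newcommand{\dep}{{=}}
\newcommand{\incforall}[1]{\FO(\subseteq)({#1}\forall)}
\newcommand{\allforall}[1]{\FO(\dep(\ldots),\bot_{\rm c},\subseteq)({#1}\forall)}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}

\begin{document}
\title{Almost-everywhere hierarchies in inclusion logic and nondeterministic linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
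\maketitle

\begin{abstract}
We prove an almost-everywhere hierarchy theorem for nondeterministic linear time, with no restriction on the amount of nondeterminism. There is a language in $\NP$ on which every nondeterministic linear-time Turing machine fails at \emph{every} sufficiently large input length, even with sublinear advice. The theorem does not relativize. It also holds for random access machines, with an arbitrarily small unbounded factor between the two time bounds. Consequently, under strict team semantics and over a vocabulary with a $k$-ary function symbol, inclusion logic with $k+1$ universal quantifiers defines a property that no sentence with $k$ universal quantifiers defines on infinitely many domain sizes.
\end{abstract}

\section{Introduction}

This article concerns the strength of the separations in the universal quantifier hierarchy of inclusion logic \cite{galliani}, and in the nondeterministic time hierarchy that lies behind it. Hannula and Kontinen \cite{hk} showed that, under the strict team semantics, the fragment with $k$ universal quantifiers satisfies
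\[ \incforall{k}=\ESO_f(k\forall)=\NRAM{n^k}, \]
where the second equality is due to Grandjean and Olive \cite{go}. They concluded from Cook's hierarchy theorem \cite{cook} that each further universal quantifier adds expressive power. The corresponding hierarchy for dependence logic \cite{dk} rests on the same theorem.

Such a separation is weak in one respect. It says that a sentence with $k$ universal quantifiers fails to define a certain property on infinitely many domain sizes. It leaves open that the same sentence is perfectly correct on infinitely many other sizes. A separation that excludes this is said to hold \emph{almost everywhere}. For deterministic time, ordinary diagonalization gives almost-everywhere separations. Whether they exist for nondeterministic time is a well-known open problem. The relevant earlier work is as follows.

\begin{itemize}
\item The hierarchy theorems of Cook \cite{cook}, Seiferas, Fischer and Meyer \cite{sfm}, and \v{Z}\'ak \cite{zak} give an error at infinitely many lengths. Fortnow and Santhanam \cite{fs11} strengthened them to exclude agreement on infinitely many polynomially long intervals of lengths.
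\item Buhrman, Fortnow and Santhanam \cite{bfs} constructed an oracle relative to which every language in NEXP agrees with a language in $\NP$ at infinitely many lengths. The obstacle is already present for linear time (see Proposition \ref{oracle}).
\item Fortnow and Santhanam \cite{fs16} proved an almost-everywhere hierarchy against machines that make \emph{fewer nondeterministic choices than the input has bits}. This is the closest earlier result. Chen, Lyu and Williams \cite{clw} built their almost-everywhere circuit lower bounds on it. The restriction is essential to the proof, which writes a complete witness into the input.
\item Recent manuscripts of OpenAI \cite{openai} and of Claude (Anthropic) \cite{claude} give subexponential algorithms for 3-SAT, contrary to the Exponential Time Hypothesis; see \cite{kundu} for an account. Strassle and Subercaseaux \cite{ss} give a subexponential deterministic simulation of nondeterministic Turing machines.
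\end{itemize}

Our starting point is the equality of \cite{hk} in the case where the vocabulary contains a $k$-ary function symbol and nothing of higher arity. Then $\incforall{k}$ is exactly nondeterministic linear time in the size of the structure. A sentence can guess any constant number of tables as large as the input, so the theorem of \cite{fs16} does not apply. We prove the following results.

\begin{enumerate}
\item Some language in $\NP$ differs from every language in $\NTIME(n)/o(n)$ at all sufficiently large lengths. In the usual notation, $\NP\not\subseteq\mbox{i.o.-}\NTIME(n)/o(n)$. On random access machines, time $n^kg(n)$ is separated almost everywhere from time $O(n^k)$ on inputs of $n^k$ words, for every unbounded, nondecreasing and easily computable $g$ (Theorem \ref{machines}).
\item Over a vocabulary with a $k$-ary function and a successor, some sentence of $\incforall{(k+1)}$ differs from every sentence of $\allforall{k}$ on all sufficiently large domain sizes. This remains true if the latter sentence uses arbitrary built-in $k$-ary relations (Theorem \ref{logic}).
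\item The higher levels of the hierarchy, including those over ordered graphs, are separated almost everywhere as well, unless every language decidable in time $2^{O(n)}$ agrees with a language in $\NP$ at infinitely many lengths (Theorem \ref{higher}).
\end{enumerate}
The first two results are unconditional. We do not obtain an unconditional separation at the higher levels.

The method is a modification of that of \cite{fs16}. There, the answers of a machine $M$ on inputs of one length are forced to describe an exhaustive search through its own witnesses. We force them instead to describe the tableau of an arbitrary deterministic computation of subexponential length. Each symbol of the tableau can be established from \emph{positive} answers of $M$, so a nondeterministic machine can do the forcing. If the deterministic computation decides whether $M$ accepts, we can reverse its outcome.

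For this we need to simulate $T$ steps of a nondeterministic random access machine in deterministic time $2^{\varepsilon T\log T}$. The usual translation into a formula has size of order $T\log^2T$, which is too large by a logarithmic factor. We therefore give a direct and complete proof. We claim no priority for subexponential simulation itself. The proof does not use \cite{openai,claude,ss}, although it may overlap with their methods.

Section 2 fixes the logics and the machine models. Section 3 proves the simulation theorem. Section 4 contains the diagonalization and the main results.

\section{Preliminaries}

We write $[n]=\{0,\ldots,n-1\}$. Logarithms are binary and structures are finite.

\subsection{Team semantics}

A \emph{team} is a set of assignments with a common domain. Formulas are in negation normal form. Under the \emph{strict semantics}, a team $X$ satisfies, in a structure $\M$,
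\begin{itemize}
\item a first-order literal, if every $s\in X$ satisfies it;
\item $\psi\wedge\theta$, if it satisfies both conjuncts;
\item $\psi\vee\theta$, if it is the disjoint union of a team satisfying $\psi$ and a team satisfying $\theta$;
\item $\exists v\psi$, if extending each $s\in X$ by one suitably chosen value of $v$ gives a team satisfying $\psi$;
\item $\forall v\psi$, if extending each $s\in X$ by all values of $v$ gives a team satisfying $\psi$.
\end{itemize}
A sentence is true if $\{\emptyset\}$ satisfies it. The dependence atom $\dep(\vec x,y)$ says that, within the team, $\vec x$ determines $y$. The inclusion atom $\vec x\subseteq\vec y$ says that each value of $\vec x$ occurs as a value of $\vec y$. The independence atom $\vec y\,\bot_{\vec x}\,\vec z$ says that, among the assignments with any given value of $\vec x$, each value of $\vec y$ occurs together with each value of $\vec z$.

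\begin{defi}
For a set $\mathcal C$ of these atom types, $\FO(\mathcal C)(k\forall)$ consists of the sentences with atoms from $\mathcal C$ in which no variable is quantified twice and at most $k$ quantifiers are universal.
\end{defi}

A \emph{built-in} relation or function has, for each $n$, one fixed interpretation on $[n]$. It need not be computable from $n$.

\subsection{Expressive power and complexity}

We use the nondeterministic random access machines (NRAMs) of \cite{go}. They have addition, truncated subtraction, tests, indirect addressing, and an instruction that guesses a number. A machine runs in \emph{time} $O(T)$ if it makes $O(T)$ steps and uses numbers of magnitude $O(T)$. We assume that it enforces both bounds itself, on all inputs and all runs. The resulting class is $\NRAM{T}$. A structure with domain $[n]$ is presented by $n$ and the tables of its relations and functions. Without the subscript, $\NTIME$ refers to multitape Turing machines.

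\begin{thm}[\cite{hk,go}]\label{capture}
For $d\ge1$, every isomorphism-closed class of structures in $\NRAM{n^d}$ is definable in $\incforall{d}$.
\end{thm}

For the converse we include independence atoms and allow built-in symbols, whose tables count as part of the input.

\begin{lem}\label{evaluate}
Over a vocabulary of arity at most $d$, where $d\geq 1$, each sentence of $\allforall{d}$ can be evaluated by an NRAM in time $O(n^d)$.
\end{lem}
\begin{proof}
Only universal quantifiers increase the size of a team. Hence every team in the evaluation has at most $n^d$ assignments. The machine guesses the choices at existential quantifiers and disjunctions, and constructs all these teams. Literals are checked by table lookup. Dependence and inclusion atoms are checked by radix sorting. For $\vec y\,\bot_{\vec x}\,\vec z$, use sorting to count the distinct values of $\vec y$, of $\vec z$ and of $\vec y\vec z$ in each class with a fixed value of $\vec x$. The atom holds exactly when the third count is always the product of the first two. Repeated addition tests this in time linear in the size of the class.
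\end{proof}

The next notion lets us treat NRAMs and Turing machines together.

\begin{defi}
A \emph{word machine} makes $T$ steps, where $T$ depends on the size of the input and the input length is polynomial in $T$. Its states, memory addresses and cell contents are strings of $O(\log T)$ bits. Each state designates an address. In one step the machine reads that cell, and nondeterministically changes its state and the content of the cell. The bound $T$, the transition relation, the initial and accepting states, and the initial memory are computable from the input in time polynomial in $T$.
\end{defi}

An NRAM running in time $O(n^k)$ is a word machine with $T=O(n^k)$. A Turing machine running in time $O(n)$ is a word machine with $T=O(n/\log n)$. For the latter, use the standard device of storing $\lceil\log n\rceil$ tape squares in each cell. Then $\lceil\log n\rceil$ moves are performed by loading the cells around the heads, changing the state, and writing the cells back.

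\section{A simulation theorem}

This section is devoted to the following theorem.

\begin{thm}\label{simulation}
For every word machine and every $\varepsilon>0$, acceptance can be decided by a deterministic Turing machine in time $2^{\varepsilon T\log T}$ for all sufficiently large $T$.
\end{thm}

Since $\varepsilon$ is arbitrary, polynomial overheads do not matter. In particular, the deterministic machine may be taken to have one tape.

We will describe a run by a matrix whose rows are time segments and whose columns are parts of the memory. To count the correct matrices, we need two algebraic lemmas. The first is an instance of the interpolation behind the non-rigidity results of Alman and Williams \cite{aw} and of Dvir and Edelman \cite{de}. The second contains Barvinok's formula for permanents of low rank \cite{barvinok}.

We regard $\{0,1\}^K$ as a group under addition modulo $2$.

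\begin{lem}\label{shift}
Let $K,r\ge1$, $m=2^K$ and $\delta\in\{0,1\}^K$. Consider the $m\times m$ matrix whose $(a,b)$ entry is $1$ if $a+b=\delta$ and $0$ otherwise. It is a sum $P_\delta+Q_\delta$ of rational matrices such that
\begin{enumerate}[(i)]
\item $P_\delta(a,b)=0$ whenever $a$ and $b$ differ in more than $r$ coordinates;
\item $Q_\delta$ has rank at most $Km/r^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $z\in\{0,1\}^K$ let $\omega(z)$ be the integer $\sum_i\delta_iz_i$, and let $\bar\omega$ be its mean. The given matrix has entries
\[ \frac1m\sum_z(-1)^{z\cdot(a+b)}(-1)^{\omega(z)}. \]
At most $r+1$ integers $j$ satisfy $|j-\bar\omega|\le r/2$. Choose a rational polynomial $f$ of degree at most $r$ with $f(j)=(-1)^j$ for all of them, and put
\[ P_\delta(a,b)=\frac1m\sum_z(-1)^{z\cdot(a+b)}f(\omega(z)). \]
Each monomial of $f(\omega(z))$ involves at most $r$ coordinates of $z$. If $a$ and $b$ differ in more than $r$ coordinates, the monomial omits one of these, and summing over that coordinate gives $0$. This proves (i).

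The difference $Q_\delta$ is a sum of multiples of the rank one matrices $\big((-1)^{z\cdot a}(-1)^{z\cdot b}\big)_{a,b}$, one for each $z$ with $|\omega(z)-\bar\omega|>r/2$. The variance of $\omega$ is at most $K/4$. By Chebyshev's inequality there are at most $Km/r^2$ such $z$.
\end{proof}

For a matrix $W$, let $\per W[X,Y]$ be the permanent of the submatrix with rows $X$ and columns $Y$. It is $0$ if $|X|\ne|Y|$, and $1$ if both sets are empty.

\begin{lem}\label{permanents}
\begin{enumerate}[(i)]
\item For matrices $W_1,W_2$ with the same index sets,
\[ \per(W_1+W_2)[X,Y]=\sum_{X=X_1\sqcup X_2}\ \sum_{Y=Y_1\sqcup Y_2}\per W_1[X_1,Y_1]\,\per W_2[X_2,Y_2]. \]
\item Let $Q=UV^{\rm T}$, where $U$ and $V$ have $\rho$ columns. Put $u_e=\sum_iU_{ei}\xi_i$ and $v_f=\sum_iV_{fi}\zeta_i$, for indeterminates $\xi_1,\ldots,\xi_\rho,\zeta_1,\ldots,\zeta_\rho$. Let $\Phi$ be the linear map that sends the monomial $\xi^\mu\zeta^\nu$ to $\mu_1!\cdots\mu_\rho!$ if $\mu=\nu$, and to $0$ otherwise. Then
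\[ \per Q[X,Y]=\Phi\Big(\prod_{e\in X}u_e\prod_{f\in Y}v_f\Big). \]
\end{enumerate}
\end{lem}
\begin{proof}
For (i), expand the product belonging to each bijection from $X$ to $Y$. For (ii), the same expansion gives a sum over colourings of $X$ and $Y$ by $\rho$ colours. The product of the corresponding entries of $U$ and $V$ is counted once for each colour-preserving bijection. If the colour classes have sizes $\mu$ in $X$ and $\nu$ in $Y$, the number of these bijections is $\Phi(\xi^\mu\zeta^\nu)$.
\end{proof}

\begin{lem}\label{matrix}
For every $\varepsilon>0$ there are an integer $m\ge1/\varepsilon$ and a deterministic algorithm with the following property. The input consists of a number $w$ and, for each row and each column of an $m\times m$ matrix with entries in $\{0,1\}^w$, a table of its allowed values. The algorithm counts the matrices in which all rows and columns are allowed. For large $w$ it runs in time $2^{\varepsilon N}$, where $N=m^2w$.
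\end{lem}
\begin{proof}
Let $\kappa$ and $h$ be integers to be chosen at the end. Put
\[ r=h^2,\qquad K=\kappa h^3,\qquad m=2^K. \]
Index the rows and the columns by $\{0,1\}^K$. Divide the $K$ coordinates into $h^3$ \emph{blocks} of size $\kappa$.

Let $E$ be the set of the $N$ bit positions $e=(a,b,i)$, where $i\in[w]$, and write $\row(e)=a$ and $\col(e)=b$. Identify a matrix with the set $X\subseteq E$ of its ones. Let $A(X)$ be $1$ if all rows of $X$ are allowed, and $0$ otherwise. Define $B(X)$ likewise for the columns. For an $E\times E$ matrix $W$ put
\[ Z(W)=\sum_{X,Y\subseteq E}A(X)B(Y)\per W[X,Y]. \]
For the identity matrix, $\per I[X,Y]$ is $1$ if $X=Y$ and $0$ otherwise. So the number we want is $Z(I)$.

\emph{Decomposing the identity.}
Partition $E$ into the \emph{bundles} $\{(a,a+\delta,i): a\in\{0,1\}^K\}$, one for each pair $(\delta,i)$. A bundle has one position in each row and one in each column. Two of its members $e,f$ are equal exactly when $\row(e)+\col(f)=\delta$. Applying Lemma \ref{shift} to each bundle gives $I=P+Q$, where
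\begin{itemize}
\item $P$ and $Q$ have no nonzero entries between different bundles;
\item $P(e,f)=0$ unless $\row(e)$ and $\col(f)$ differ in at most $r$ coordinates;
\item $Q=UV^{\rm T}$, where $U$ and $V$ have $\rho\le KN/r^2=\kappa N/h$ columns.
\end{itemize}
These matrices are assembled from finitely many fixed rational matrices.

Take an indeterminate $y_j$ for each block $j$. Obtain $P(y)$ by multiplying each entry $P(e,f)$ by those $y_j$ for which $\row(e)$ and $\col(f)$ differ somewhere in block $j$. The entries of $P(y)$ have degree at most $r$. Hence the polynomial
\[ H(y)=Z(P(y)+Q) \]
has degree at most $rN$, and $H(1,\ldots,1)=Z(I)$. As there are $h^3$ indeterminates, every monomial of $H$ has degree at most $rN/h^3=N/h$ in at least one of them. It therefore suffices to compute, for each $j$, the sum $H_j$ of the terms of $H$ whose degree in $y_j$ is at most $N/h$. Every coefficient of $H$ can then be read from some $H_j$.

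\emph{Computing $H_j$.}
For $\pi\in\{0,1\}^\kappa$, let $R_\pi$ consist of the positions whose row index equals $\pi$ on block $j$. Define $C_\pi$ in the same way from the column index. Each of these sets has $N/2^\kappa$ elements. Since $R_\pi$ is a union of rows and $C_\pi$ is a union of columns, we have factorizations
\[ A(X)=\prod_\pi A_\pi(X),\qquad B(Y)=\prod_\pi B_\pi(Y), \]
where $A_\pi$ depends only on $X\cap R_\pi$ and $B_\pi$ only on $Y\cap C_\pi$.

Write $P(y)=P'+P''$, where $P'$ retains the entries in $\bigcup_\pi R_\pi\times C_\pi$. Then $y_j$ does not occur in $P'$, and it occurs exactly to the first power in each nonzero entry of $P''$. Moreover,
\[ \per P'[X,Y]=\prod_\pi\per P'[X\cap R_\pi,Y\cap C_\pi]. \]
Apply Lemma \ref{permanents} to $P''+P'+Q$, extending $\Phi$ linearly over $\mathbb Q[y]$. This gives
\begin{equation}\label{expansion}
H_j=\sum_{|X_0|=|Y_0|\le N/h}\per P''[X_0,Y_0]\cdot\Phi\Big(\prod_\pi F_\pi(X_0,Y_0)\Big),
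\end{equation}
where $F_\pi(X_0,Y_0)$ is the polynomial
\[ \sum A_\pi(X_0\cup X_1\cup X_2)\,B_\pi(Y_0\cup Y_1\cup Y_2)\,\per P'[X_1,Y_1]\prod_{e\in X_2}u_e\prod_{f\in Y_2}v_f. \]
Here the sum is over disjoint $X_1,X_2\subseteq R_\pi\setminus X_0$ and disjoint $Y_1,Y_2\subseteq C_\pi\setminus Y_0$.

\emph{Running time.}
We evaluate \eqref{expansion} directly, storing polynomials as lists of coefficients. There are $2^{O(N\log h/h)}$ pairs $(X_0,Y_0)$. Each $F_\pi$ has at most $9^{N/2^\kappa}$ summands. Each permanent is a product of constant-size permanents, one for each bundle. All polynomials that occur have degree at most $N$ in $\xi$, at most $N$ in $\zeta$, and at most $rN$ in $y$. So they have at most
\[ \binom{N+\rho}{\rho}^2(rN+1)^{h^3} \]
monomials, and their coefficients have polynomially many bits. Each input table has at most $2^{N/m}$ entries. For $h\geq2\kappa$ the total time is thus
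\[ 2^{O\left(2^{-\kappa}+(\kappa/h)\log h+1/m\right)N}\cdot N^{O(h^3)}, \]
with an absolute constant in the first exponent. Choose first $\kappa$ and then $h$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simulation}]
Let $m$ be given by Lemma \ref{matrix} for a small $\varepsilon'>0$. Put $T'=\lceil T/m\rceil$. We let halting states idle, and divide a run into $m$ segments of $T'$ steps.

Choose a prime $p\ge m$, polynomial in $T$ and larger than all addresses. For $\lambda,\lambda'\in[p]$, say that the address $x$ is in \emph{class} $((\lambda x+\lambda')\bmod p)\bmod m$. If $\lambda,\lambda'$ are random, the classes of distinct addresses are pairwise independent, and each class has probability at most $2/m$. Fix a run, a segment and a class. The number of distinct addresses of this class used in this segment has mean and variance at most $2T'/m$. It exceeds $3T'/m$ with probability at most $2m/T'$. Hence, for large $T$, every run admits a choice of $\lambda,\lambda'$ for which all $m^2$ of these numbers are at most $3T'/m$.

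Try all $\lambda,\lambda'$ and all sequences of states $s_0,\ldots,s_m$, with $s_0$ initial and $s_m$ accepting. There are polynomially many choices. For each of them consider $m\times m$ matrices whose entry $(a,b)$ is a list of at most $3T'/m$ triples
\[ (\mbox{address},\ \mbox{old value},\ \mbox{new value}), \]
with distinct addresses of class $b$. An entry is encoded by $w=O(T\log T/m^2)$ bits, where the constant depends only on the machine. Rows and columns are allowed as follows.
\begin{itemize}
\item Row $a$ is allowed if its entries have the stated form and some sequence of $T'$ steps leads from $s_a$ to $s_{a+1}$, uses only the listed addresses, and transforms their old values into their new values.
\item A column is allowed if each old value in it equals the new value in the nearest earlier triple with the same address. If there is no such triple, it must equal the initial content of that address.
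\end{itemize}
An accepting run gives an allowed matrix for one of our choices. Conversely, take an allowed matrix and concatenate the sequences of steps provided by its rows. By induction on $a$, the column conditions ensure that the old values in row $a$ are the actual memory contents after the first $a$ segments. So the concatenation is an accepting run.

The tables of allowed rows and columns are computed by exhaustive search in time $2^{O(T\log T/m)}$. Lemma \ref{matrix} then takes time $2^{O(\varepsilon'T\log T)}$. Both constants in the exponents are independent of $\varepsilon'$, and $1/m\le\varepsilon'$. The theorem follows by taking $\varepsilon'$ small enough.
\end{proof}

\section{Almost-everywhere hierarchies}

\subsection{Diagonalization at a single size}

An input of \emph{size} $n$ will be a word $x\in[q]^\ell$, where $\ell=n^k$ and either $q=n$ or $q=2$. We call the choice of $k\geq 1$ and of one of these two alternatives a \emph{format}. Thus $x$ is the table of a $k$-ary function or relation on $[n]$. An NRAM receives $n$, and receives $x$ with one digit in each cell. Throughout, $g$ is a positive, nondecreasing and unbounded function that is computable on a deterministic RAM in time $O(n)$.

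\begin{lem}\label{force}
For every format, every $d\ge k$ and every $g$, there is a problem $L\in\NRAM{n^dg(n)}$ with the following property.

Let $c\ge4$ be an integer and put $b=\lfloor\ell/c\rfloor$. Let $M$ be an NRAM running in time $O(n^d)$ on inputs $(n,x,\alpha)$ with $x\in[q]^\ell$ and $\alpha\in[q]^b$. Let $D$ be a deterministic one-tape Turing machine that halts on these inputs within $q^{b/2}$ steps for large $n$. Then there is a binary word $e$ such that, for all sufficiently large $n$, all $\alpha\in[q]^b$ and all $u\in[q]^{\ell-3b-2|e|}$, at least one of the following holds:
\begin{enumerate}[(i)]
\item for some $x\in[q]^\ell$ ending in $u$, the answer of $M$ on $(n,x,\alpha)$ differs from the answer of $L$ on $x$;
\item for $x_0=e\,\alpha\,0^{2b+|e|}\,u$, the machine $M$ accepts $(n,x_0,\alpha)$ if and only if $D$ rejects $(n,x_0,\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
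We first fix conventions for $D$. Its input is $x\alpha$, with each digit $v$ written as $1^v0^{q-v}$. The length of this word determines $n$. The machine starts at square $0$. To reject, it returns to that square, writes a fixed symbol, and remains there forever in a fixed state. We run it on a circular tape with $J=q^b$ squares. For large $n$ it neither goes round the tape nor takes as many as $J-1$ steps to finish.

A \emph{tableau symbol} records the content of a square, together with the state if the head is on that square. If $\sigma(t,p)$ is the tableau symbol at time $t$ and position $p$, then
\begin{equation}\label{rule}
\sigma(t,p)=\Delta\big(\sigma(t-1,p-1),\sigma(t-1,p),\sigma(t-1,p+1)\big)
\end{equation}
for a finite table $\Delta$, with positions taken modulo $J$. There is a symbol ${\sf rej}$ such that $D$ rejects exactly when $\sigma(J-1,0)={\sf rej}$.

Let $e$ be a self-delimiting binary description of $c$, of the program $M$, and of $D$ in this form. We represent the tableau symbols by nonzero binary words of length $|e|$.

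\emph{Definition of $L$.}
On an input of size $n$, our NRAM parses the input as
\[ e\,\alpha\,t\,p\,s\,u,\qquad|\alpha|=|t|=|p|=b,\quad|s|=|e|, \]
and rejects if this is impossible. It regards $t$ and $p$ as numbers below $J$, written in base $q$. Keeping $e,\alpha,u$ fixed, we denote this input by $\langle t,p,s\rangle$. In particular $x_0=\langle0,0,0\rangle$. Let $\sigma$ be the tableau of $D$ on $(n,x_0,\alpha)$.

To \emph{verify} a word $x$ means to guess a run of $M$ on $(n,x,\alpha)$, and to reject unless that run accepts. The machine proceeds as follows.
\begin{itemize}
\item On $x_0$, it verifies $\langle J-1,0,{\sf rej}\rangle$ and accepts.
\item On $\langle0,p,s\rangle$, where $s$ is a tableau symbol, it accepts if and only if $s=\sigma(0,p)$.
\item On $\langle t,p,s\rangle$, where $t>0$ and $s$ is a tableau symbol, it guesses tableau symbols $s_{-1},s_0,s_1$ with $\Delta(s_{-1},s_0,s_1)=s$. It then verifies $\langle t-1,p+i,s_i\rangle$ for $i=-1,0,1$ and accepts.
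\item It rejects all other inputs.
\end{itemize}
In addition, it rejects on any run that would take more than $n^dg(n)$ steps or would use a larger number than this. The accepted problem $L$ is therefore in $\NRAM{n^dg(n)}$.

Now fix $c,M,D$, and hence $e$. Parsing, changing $t$ and $p$ by one, and writing the words to be verified take $O(\ell)$ steps. The same holds for finding $\sigma(0,p)$. Indeed, the leading digits of $p$ select a digit of $x_0\alpha$, if they are in range, and the last digit of $p$ selects a square in its representation. The at most three runs of $M$ are simulated in interleaved parts of the memory. This increases the number of steps and the magnitude of the numbers by a constant factor depending on $e$. Since $g$ tends to infinity, no run on an input beginning with $e$ is cut off when $n$ is large.

\emph{Correctness.}
Fix such an $n$, together with $\alpha$ and $u$, and suppose that (i) fails. Then $M$ accepts $(n,\langle t,p,s\rangle,\alpha)$ exactly when $\langle t,p,s\rangle\in L$. We claim that, for every tableau symbol $s$,
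\begin{equation}\label{truth}
\langle t,p,s\rangle\in L\iff\sigma(t,p)=s.
\end{equation}
For $t=0$ this is the definition of $L$. Let $t>0$. By the induction hypothesis and the agreement of $M$ with $L$, the word $\langle t-1,p+i,s_i\rangle$ can be verified exactly when $s_i=\sigma(t-1,p+i)$. So \eqref{truth} follows from \eqref{rule}.

Finally, using the agreement twice and then \eqref{truth}, we obtain
\begin{align*}
M\mbox{ accepts }(n,x_0,\alpha)&\iff x_0\in L\iff\langle J-1,0,{\sf rej}\rangle\in L\\
&\iff D\mbox{ rejects }(n,x_0,\alpha).
\end{align*}
This is (ii).
\end{proof}

\subsection{Separations at every large size}

\emph{Advice} is an additional input word over $[q]$ that depends only on $n$.

\begin{thm}\label{machines}
\begin{enumerate}[(a)]
\item For every $k\ge1$ there is a problem $L\in\NRAM{n^kg(n)}$, with inputs in $[n]^{n^k}$, such that the following holds. Every NRAM with time $O(n^k)$ and $o(n^k)$ digits of advice errs on $L$ at all sufficiently large sizes $n$. It errs on $n^{(1-o(1))n^k}$ inputs of size $n$.
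\item There is a binary language $L\in\NRAM{n\,g(n)}\subseteq\NP$ such that the following holds. Every nondeterministic multitape Turing machine with time $O(n)$ and $o(n)$ bits of advice errs on $L$ at all sufficiently large lengths $n$. It errs on $2^{(1-o(1))n}$ words of length $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $L$ from Lemma \ref{force} with $d=k$. Use the format $(q,\ell)=(n,n^k)$ for (a), and $(q,\ell)=(2,n)$ for (b).

Consider a machine as in the statement, and fix $c\ge4$. We may assume that its advice is self-delimiting and that it ignores anything following the advice. For large $n$, pad the advice with zeros to a word $\alpha$ of length $b=\lfloor\ell/c\rfloor$. In case (a), let $M$ be the given machine. In case (b), let $M$ be an NRAM that simulates it step by step.

In both cases the given machine is a word machine with $T\log T=O(\ell\log q)$. By Theorem \ref{simulation}, for a small enough $\varepsilon$, some deterministic one-tape machine $D$ decides whether $M$ accepts $(n,x,\alpha')$, for arbitrary $x\in[q]^\ell$ and $\alpha'\in[q]^b$. It does so within $q^{b/2}$ steps for large $n$.

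For this $D$, alternative (ii) of Lemma \ref{force} is impossible. So (i) holds for every large $n$ and every $u$. Different words $u$ give different erroneous inputs. There are consequently at least
\[ q^{\ell-3b-2|e|}\ \ge\ q^{(1-3/c)\ell-2|e|} \]
errors at every sufficiently large size. The problem $L$ does not depend on $c$, and $c$ was arbitrary. This gives the stated bounds.
\end{proof}

Let $\tau_k$ consist of a constant $0$, a unary function symbol $S$ and a $k$-ary function symbol $F$.

\begin{thm}\label{logic}
For every $k\ge1$ there is a $\tau_k$-sentence $\phi\in\incforall{(k+1)}$ with the following property. Let $\psi$ be any sentence of $\allforall{k}$ over $\tau_k$, possibly with built-in relations of arity at most $k$ and built-in functions of arity less than $k$. Then $\phi$ and $\psi$ disagree on some structure with domain $[n]$, for every sufficiently large $n$. In fact they disagree on $n^{(1-o(1))n^k}$ pairwise non-isomorphic such structures.
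\end{thm}
\begin{proof}
For $x\in[n]^{n^k}$, let $\M_x$ be the structure on $[n]$ in which $0$ has its usual meaning, $S(i)=i+1\bmod n$, and $x$ is the table of $F$. An isomorphism between two such structures fixes $0$ and commutes with $S$. It is therefore the identity, and distinct words give non-isomorphic structures.

Take $L$ from Theorem \ref{machines}(a) with $g(n)=n$. Let $\mathcal K$ be the class of structures isomorphic to $\M_x$ for some $x\in L$. To recognize $\mathcal K$, follow $S$ from $0$, check that it is a single cycle through the whole domain, and rename the elements in this order. Then run the machine for $L$ on the renamed table of $F$. Thus $\mathcal K\in\NRAM{n^{k+1}}$, and by Theorem \ref{capture} it is defined by some $\phi\in\incforall{(k+1)}$.

The built-in symbols of $\psi$ can be stored in $O(n^k/\log n)=o(n^k)$ digits from $[n]$, by packing $\lfloor\log n\rfloor$ bits of each relation into one digit. They can be unpacked in time $O(n^k)$, using a table for division by two on $[n]$. By Lemma \ref{evaluate}, an NRAM with time $O(n^k)$ and this advice decides whether $\M_x\models\psi$. Theorem \ref{machines}(a) now gives the claim.
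\end{proof}

The arity $k$ matters here. With a $(k+1)$-ary relation in the vocabulary, a separation would be easy, since a machine with time $O(n^k)$ could not read its input. Over $\tau_k$ it can.

\subsection{Relativization and the higher levels}

The construction of Buhrman, Fortnow and Santhanam \cite{bfs} shows that Theorem \ref{machines}(b) has no relativizing proof. We recall it in the form needed for linear time.

\begin{prop}\label{oracle}
There is an oracle $A$ such that every language in $\NP^A$ agrees with a language in $\NTIME^A(n)$ at infinitely many lengths.
\end{prop}
\begin{proof}
Start with $A=\emptyset$, and list the nondeterministic polynomial-time oracle machines so that each occurs infinitely often. At the stage for a machine $M$, choose $n$ so large that $M$ makes at most $2^n$ steps on inputs of length $n$. Require also that $4n$ exceeds the lengths of all words that were added, or could have been queried, at earlier stages.

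While $M^A$ accepts some unmarked $x\in\{0,1\}^n$, mark $x$ and protect the queries of one accepting run. Then add to $A$ an unprotected word $xz$ with $|z|=3n$. Such a word exists because at most $2^{2n}$ words are protected. When the process stops, $M^A$ accepts a word $x$ of length $n$ exactly when $xz\in A$ for some $z$ of length $3n$. Later stages preserve this, and the condition is in $\NTIME^A(n)$.
\end{proof}

Lemma \ref{force} holds for all $d\ge k$, and it has a consequence even when no fast simulation is known. Write ${\rm E}={\rm DTIME}(2^{O(n)})$.

\begin{thm}\label{higher}
Let $d\ge k\ge1$, and consider the vocabulary $\{0,S,F\}$, where $F$ is a $k$-ary function or relation symbol. At least one of the following holds.
\begin{enumerate}[(i)]
\item Some sentence of $\incforall{(d+1)}$ differs from every sentence of $\allforall{d}$ at all sufficiently large domain sizes.
\item Every language in ${\rm E}$ agrees with a language in $\NP$ at infinitely many lengths.
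\end{enumerate}
\end{thm}
\begin{proof}
Take $L$ from Lemma \ref{force} for the format of $F$, with $g(n)=n$. Construct $\phi\in\incforall{(d+1)}$ from $L$ as in the proof of Theorem \ref{logic}. Suppose that (i) fails. By Lemma \ref{evaluate}, some NRAM $M$ with time $O(n^d)$, which ignores $\alpha$, agrees with $L$ at infinitely many sizes. Call these sizes \emph{good}.

Let $A\in{\rm E}$, put $c=4$, and let $m(n)=\lfloor\ell/C\rfloor$ for a large integer $C$. Let $D$ reject $(n,x,\alpha)$ exactly when the last $m(n)$ digits of $x$ form a binary word in $A$. If $C$ is large enough, then $D$ satisfies the time bound in Lemma \ref{force}, and $m(n)\le\ell-3b-2|e|$ for large $n$.

At every large good size, alternative (ii) of that lemma holds for all $\alpha$ and $u$. Taking $\alpha=0^b$, we find that a word $y$ of length $m(n)$ is in $A$ if and only if $M$ accepts the input $e\,0\cdots0\,y$ of size $n$.

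The sizes $n$ with a given value of $m(n)$ form an interval of at most $C$ integers. Fix a residue class modulo $C$ that contains infinitely many good sizes. On input $y$, find the unique $n$ in this class with $m(n)=|y|$, rejecting if there is none, and run $M$ as above. This is a nondeterministic polynomial-time algorithm that is correct for $A$ at infinitely many lengths.
\end{proof}

We can now compare the two forms of the hierarchy.

\begin{cor}
Over $\tau_k$, the inclusion $\incforall{d}\le\incforall{(d+1)}$ is strict almost everywhere for $d=k$. It is strict almost everywhere for every $d\geq k$, provided that some language in ${\rm E}$ differs from each language in $\NP$ at all sufficiently large lengths.
\end{cor}

\section{Conclusion}

We have shown that nondeterministic linear time has an almost-everywhere hierarchy, and that the corresponding step of the universal quantifier hierarchy is visible at every large domain size. The proof combines a subexponential deterministic simulation with a diagonalization that uses only positive answers of the opposing machine.

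Removing the hypothesis from the higher levels remains open. A first case is the step from two to three universal quantifiers over ordered graphs. There a sentence can guess of the order of $n^2\log n$ bits, while the input has only $n^2$. Lemma \ref{force} would settle this case if the exponent in Theorem \ref{simulation} could be reduced from $\varepsilon T\log T$ to $\varepsilon T$.

\end{document}
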